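# Normalized Nash blowups resolve surface singularities in positive characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every algebraic surface over an algebraically closed field of positive characteristic is desingularized by finitely many normalized Nash blowups. Together with Spivakovsky's theorem in characteristic zero, this settles the normalized Semple–Nash problem in dimension two. In every dimension, we prove that normalized Nash blowups uniformize divisorial valuations in positive characteristic.

## 1. Introduction

Let $X$ be a variety of dimension $d$ over an algebraically closed field $k$, with function field $K$. Its *Nash blowup* is the space of tangent spaces at smooth points and their limits. Equivalently, it is the blowup of the image of $\bigwedge^d\Omega_{X/k}$ in $\bigwedge^d\Omega_{K/k}$. Let $X_0$ be the normalization of $X$, and let $X_{i+1}$ be the normalization of the Nash blowup of $X_i$. The normalized form of the question of Semple [Se] and Nash asks whether $X_i$ is smooth for large $i$. A positive answer gives a resolution of singularities that involves no choices.

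This question is the starting point of Yasuda's paper [Ya], which proposes replacing the iteration by a single higher Nash blowup. That proposal fails for the $A_3$ surface singularity, both in characteristic zero [To] and in positive characteristic [DN2]. For the iteration itself, the following was known.

* **Surfaces in characteristic zero.** The answer is positive, by Spivakovsky [Sp]. His proof builds on Hironaka's reduction [Hi] to sandwiched singularities, that is, normal singularities birationally dominating a smooth surface. The toric case is due to González-Sprinberg [GS].
* **Dimension at least four.** The answer is negative in every characteristic, by Castillo, Duarte, Leyton-Álvarez and Liendo [CDLL].
* **Positive characteristic.** Without normalization the process fails even for curves [No]. Duarte and Núñez-Betancourt [DN1] proved that the Nash blowup of a singular normal variety is never an isomorphism. Duarte, Jeffries and Núñez-Betancourt [DJN] proved termination for normal *toric* surfaces.

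The case of general surfaces in positive characteristic is listed as open in [CDLL, problem (C)]. We settle it. **Throughout, $k$ has characteristic $p>0$.**

**Theorem A.** *If $X$ is a surface, then $X_i$ is smooth for all large $i$.*

There is no restriction on $p$ or on the singularities. Dimension three is now the only dimension in which the normalized problem is undecided.

The first step is a positive characteristic counterpart of Hironaka's theorem.

**Theorem B.** *Let $X$ have any dimension, and let $v$ be a divisorial valuation of $K/k$ with a centre on $X$. For all large $i$, the local ring of $X_i$ at the centre of $v$ is regular.*

As in [Hi, Sp], this reduces Theorem A to sandwiched singularities. The second and main step is Theorem C in §3, which restricts the base points of the Gauss map of a sandwiched singularity. It shows that any singularity surviving forever would eventually become toric.

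We use three established results:

1. Normal surfaces have minimal resolutions [Ab, Li]. Thus we do not reprove the existence of resolutions.
2. Zariski's theory of complete ideals [ZS, Appendix 5], recalled in §4.2.
3. Iterated normalized Nash blowups resolve normal toric surfaces over $k$ [DJN].

## 2. Divisorial valuations

The finiteness argument below is modelled on the proof of Christol's theorem by the Cartier operator, due to Speyer and Bridy (see [Br]).

*Proof of Theorem B.* Let $A_i$ be the local ring of $X_i$ at the centre of $v$. The images of $\bigwedge^d\Omega_{A_i/k}$ generate an increasing chain of submodules of the free rank one $\mathcal O_v$-module $\bigwedge^d\Omega_{\mathcal O_v/k}$. The chain stabilizes. After renumbering, all its members are generated by
$$dx=dx_1\wedge\dots\wedge dx_d,\qquad x_j\in A_0 .$$
The $x_j$ form a $p$-basis of $K$. Let $\partial_j$ be the dual derivations. Then $A_{i+1}$ is the localization, at the centre of $v$, of the normalization of
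$$A_i[\partial_jf: f\in A_i,\ 1\le j\le d].\tag{2.1}$$
So $A_\infty=\bigcup A_i$ is normal and stable under the $\partial_j$.

Write $f=\sum_\alpha C_\alpha(f)^px^\alpha$ for $f\in K$, where $0\le\alpha_j<p$, and put $\alpha^*_j=p-1-\alpha_j$. Then
$$C_\alpha(f)^p=(-1)^d(\partial_1\cdots\partial_d)^{p-1}(x^{\alpha^*}f).$$
By normality, $A_\infty$ is stable under every $C_\alpha$.

Choose a normal projective model $T$ of $K$ and an effective divisor $D$ on $T$ that is at least the sum of the polar divisors of the $x_j$. The space
$$L_D=\{f\in K: f\,dx\in H^0(T,\omega_T(D))\}$$
is finite-dimensional. The Cartier operator maps $\omega_T(pD)$ to $\omega_T(D)$ and sends $x^{\alpha^*}f\,dx$ to $C_\alpha(f)\,dx$. Hence $L_D$ is stable under every $C_\alpha$. Take $D$ so large that $L_D$ contains the $x_j$ and generators of a $k$-algebra of which $A_0$ is a localization.

Put $B=k[L_D\cap A_\infty]$. Its generators lie in $B^p[x_1,\dots,x_d]$. So $B$ is stable under the $\partial_j$, and $\Omega_{B/k}$ is generated by $dx_1,\dots,dx_d$. In particular $B$ is smooth.

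The localization $B'$ of $B$ at the centre of $v$ contains $A_0$, and hence every $A_i$ by (2.1). Since $B$ is finitely generated, $B'\subset A_i$ for large $i$. Thus $A_i=B'$. ∎

**Corollary 2.1.** *Let $X$ be a surface and $Y\to X_0$ a proper birational morphism with $Y$ smooth. For large $i$, the rational map $X_i\dashrightarrow Y$ is defined at all singular points of $X_i$. If $Y$ is the minimal resolution, it is a morphism.*

*Proof.* Suppose the map is undefined at a closed point $x$. By Zariski's main theorem, $x$ is the centre of one of the finitely many exceptional curves of $Y\to X_0$. For large $i$, Theorem B shows that $x$ is smooth. If $Y$ is minimal, the minimal resolution of $X_i$ dominates $Y$, so the map is also defined at smooth points. ∎

## 3. Base points and the proof of Theorem A

Let $O$ be a closed point of a smooth surface, with local ring $R$. Fix a regular parameter $u\in R$. We consider points $P$ infinitely near to $O$, including $O$ itself, and write $R_P$ for their local rings.

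The *boundary* at $P$ is the reduced total transform of $u=0$. We call $P$ *free* if the boundary has one branch at $P$, and a *corner* if it has two. A *corner divisor* is the exceptional curve of the blowup of a corner.

Let $Z\to\operatorname{Spec}R$ be projective and birational, with $Z$ normal. Let $\mathcal K(Z)$ be the set of $P$ such that $R_P$ does not dominate a local ring of $Z$. This set is finite and closed under passing to predecessors.

If $P\notin\mathcal K(Z)$, let $A$ be the local ring of $Z$ dominated by $R_P$, and put
$$N_P(Z)=\sum_{f,g\in A}R_P\,df\wedge dg .$$
The ring $R_P$ dominates a local ring of the normalized Nash blowup of $Z$ exactly when $N_P(Z)$ is principal.

**Theorem C.** *Let $P^*\notin\mathcal K(Z)$ be free. Then $N_{P^*}(Z)$ is principal in each of the following cases.*

1. *$P^*$ lies on a corner divisor none of whose free points belongs to $\mathcal K(Z)$.*
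2. *All points between $O$ and $P^*$ are free.*

We prove Theorem C in §§4–6.

*Proof of Theorem A.* Suppose no $X_i$ is smooth. Each $X_i$ has finitely many singular points, and singular points of $X_{i+1}$ map to singular points of $X_i$. So there is a compatible sequence of singular points, with local rings $A_0\subset A_1\subset\cdots$. Choose a valuation ring of $K$, with residue field $k$, dominating all the $A_i$.

By Corollary 2.1 we may discard finitely many terms and assume that all $X_i$ dominate a smooth surface $Y$, proper over the original $X_0$. Let $O=P_0$ be the centre of the valuation on $Y$, and let $P_1,P_2,\dots$ be its centres under successive point blowups. Choose $u$ as above, and put $\mathcal K_i=\mathcal K(X_i\times_Y\operatorname{Spec}R)$.

For fixed $j$ and large $i$, Corollary 2.1 shows that $A_i$ dominates $R_{P_j}$. The two rings differ, because $A_i$ is singular. Therefore
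$$P_j\in\mathcal K_i\quad\text{for all large }i.\tag{3.1}$$

Let $\mathcal R_i$ be the finite set of corner divisors having a free point in $\mathcal K_i$. By Theorem C(1), $\mathcal R_{i+1}=\mathcal R_i$. Call this set $\mathcal R$.

If $P_j$ is a corner and $P_{j+1}$ is free, then the exceptional curve of $P_j$ belongs to $\mathcal R$, by (3.1). This happens for only finitely many $j$. So the $P_j$ are eventually all free or eventually all corners.

*Suppose $P_j$ is free for all $j\ge j_0$.* Choose $i$ such that $A_i$ dominates $R_{P_{j_0}}$. Then $A_i,A_{i+1},\dots$ are local rings of normal projective modifications of $\operatorname{Spec}R_{P_{j_0}}$. Choose $j\ge j_0$ with $P_j\notin\mathcal K_i$. Applying Theorem C(2) repeatedly, with origin $P_{j_0}$ and its boundary, shows that $R_{P_j}$ dominates every $A_{i'}$. This contradicts (3.1).

*Suppose the $P_j$ are eventually all corners.* Choose a corner $P_j$ at which no divisor of $\mathcal R$ is centred. For every $i$, all points of $\mathcal K_i$ infinitely near to $P_j$ are corners, since a first free one would lie on a divisor of $\mathcal R$.

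Hence all divisors of $X_i$ centred at $P_j$ are monomial in the two boundary equations at $P_j$. A normal projective modification of $\operatorname{Spec}R_{P_j}$ is determined by its exceptional divisors. So, for large $i$, the singularity $A_i$ is étale locally toric. Normalized Nash blowups commute with étale morphisms, so [DJN] shows that $A_{i'}$ is regular for large $i'$. This is again a contradiction. ∎

## 4. Functions on a sandwiched singularity

### 4.1 Coordinates and forms

Let $P$ be free, and let $S_P$ be the completion of $R_P$, with maximal ideal $\mathfrak m_P$. *Coordinates* $(s,t)$ at $P$ are regular parameters of $S_P$ such that $t=0$ is the boundary. Put
$$\Omega_P=S_P\,\frac{dt}{t}\oplus S_P\,ds,$$
using continuous differentials. Unless stated otherwise, *order* and *initial form* are taken along the boundary. A form $\eta$ of order $a$ is *primitive* if $t^{-a}\eta$ is part of a basis of $\Omega_P$.

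For a rank two submodule $M\subset\Omega_P$, let $N(M)\subset S_P\cong\bigwedge^2\Omega_P$ be the ideal generated by wedge products of elements of $M$. If $\eta\in M$ is primitive of order $a=\operatorname{ord}M$, then
$$N(M)=\eta\wedge M,\qquad M=S_P\eta+t^{-a}N(M)\,\Omega_P.\tag{4.1}$$

An ideal is *pure* if it is generated by a power of $t$. An ideal of order $\kappa$ is *tame* if it contains $t^{\kappa+1}$, or contains some $t^\kappa h$ with $\operatorname{ord}_s h(s,0)\le1$. Pure ideals are tame, and sums of tame ideals are tame.

Let $P'$ be a *next free point* after $P$, meaning that all points strictly between them are corners. The boundary at $P'$ is a divisor $E$ whose valuation $v$ is monomial in $(s,t)$:
$$v(t)=q,\qquad v(s)=m,\qquad 1\le m\le q,\quad \gcd(m,q)=1.\tag{4.2}$$
Its *slope* $m/q$ does not depend on the coordinates. It is a corner divisor exactly when $q>1$. The function $z=s^q/t^m$ is a coordinate on $E$. The free points of $E$ are given by $z\in k^*$ if $q>1$, and by $z\in k$ if $q=1$.

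For $\gamma=(n,j)\in\mathbb Z^2$, write $\chi^\gamma=t^ns^j$, $j(\gamma)=j$ and $v(\gamma)=v(\chi^\gamma)$.

### 4.2 Generators

Fix $Z$ and a free point $P^*\notin\mathcal K(Z)$. The *path* is the sequence of points from $O$ to $P^*$.

By Zariski's theory, $Z$ is the blowup of a product of simple complete ideals $I_1,\dots,I_r$, one for each exceptional curve of $Z$. Let $I$ be one of them, with divisor $D$. Let $Y_D$ be the shortest sequence of point blowups producing $D$. The points blown up lie in $\mathcal K(Z)$. The sheaf $I\mathcal O_{Y_D}$ is invertible, of degree one on $D$ and degree zero on the other exceptional curves.

For general $\psi\in I$, the strict transform $C$ of $\psi=0$ therefore meets the exceptional locus transversally at a single general point of $D$, and
$$H^0(Y_D,\mathcal O(C))=I/\psi .$$
The *points of $C$* are the points blown up in $Y_D$, together with $C\cap D$. We choose $\psi$ so that $C\cap D$ is free and off the path, and so that $\psi$ generates $IR_{P^*}$. The local ring $A$ of $Z$ under $P^*$ is then a localization of $R[I_1/\psi_1,\dots,I_r/\psi_r]$.

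Pass to $\widehat R=k[[u,y]]$. Up to a unit, $\psi$ is an irreducible Weierstrass polynomial in $y$. Weierstrass division gives
$$I\widehat R/\psi=\widehat R\oplus V_C,\qquad V_C=\{f/\psi: f\in I\widehat R\cap k[[u]][y],\ \deg f<\deg\psi\}.$$

For a free point $P$ on the path, define
$$M_P=\big\langle\, du,\ dy,\ dV_C\ :\ P\text{ is not a point of }C\,\big\rangle\subset\Omega_P.$$
All the functions differentiated here lie in $S_P$. We have $M_{P^*}=S_{P^*}\,dA$. So, to prove Theorem C, it suffices to show that $N(M_{P^*})$ is pure.

**Lemma 4.1.** *Let $Q$ be a free point of $C$, with boundary $E$.*

*(a) The initial form of every nonzero $g\in V_C$ has a pole at $Q$.*

*(b) Suppose $g\in V_C$ has order $n$ and its initial form has a pole of order $e$. For all $n'\ge n$ and $1\le e'\le e$, some element of $V_C$ has order $n'$ and pole order $e'$.*

*(c) Suppose $Q\ne O$. Use the notation (4.2) at the preceding free point $P$, and put $\zeta=z(Q)$. For $g$ as in (b), the initial form is*
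$$\chi^\gamma\,\frac{F(z)}{(z-\zeta)^e},\qquad \deg F<e,\quad F(\zeta)\neq0,$$
*where $\gamma$ is the unique lattice point with $v(\gamma)=n$ and $0\le j(\gamma)<q$.*

*Proof.* Subscripts denote strict transforms.

(a) Write $g=u^Nf/\psi$ with $u\nmid f$ and $\deg f<\deg\psi$. Put $\epsilon=\operatorname{ord}_Eu$. The projection formula gives
$$\epsilon\,(f_Q\cdot E)_Q\le(f\cdot u)_O\le\deg f<\deg\psi=(\psi\cdot u)_O=\epsilon\,(\psi_Q\cdot E)_Q .$$

(b) Since $H^1(Y_D,\mathcal O)=0$, restriction identifies $V_C$ with $H^0(\mathcal O_C(C))$. So, for $h\in R_Q$, there is $g'\in V_C$ with the same image as $hg$ in $H^0(\mathcal O_C(C))$. The difference $g'-hg$ is regular over a neighbourhood of $Q$, and hence lies in $S_Q$.

Choose $h$ so that $hg$ has order $n'$ and pole order $e'$. By (a), the regular function $g'-hg$ cannot have order below $n'$. Thus $g'$ is as required.

(c) The irreducible series $\psi_P$ has $v$-initial form $(s^q-\zeta t^m)^{e_0}$ up to a constant, where $qe_0=\operatorname{ord}_s\psi_P(s,0)$. By (a) at $P$, we have $\operatorname{ord}_sf_P(s,0)<qe_0$. So the $v$-initial form of $f_P$ has degree less than $qe_0$ in $s$. Divide, and cancel common factors. ∎

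Parts (b) and (c) have the following consequence. Consider several curves $C$, each having a free point on $E$, and let $c$ be the least order of an element of their spaces $V_C$.

**(4.3)** *Either the initial forms of order $c$ are all proportional, or their span contains*
$$\frac{\chi^\gamma}{(z-\zeta)(z-\zeta')}\quad\text{and}\quad\frac{\chi^\gamma z}{(z-\zeta)(z-\zeta')},$$
*where $\zeta,\zeta'$ are coordinates of such points, possibly equal.*

Indeed, if they are not all proportional, there is either a double pole or a pair of distinct simple poles.

## 5. Families of Laurent series

Fix $P,P',E,v$ as in (4.2), and write $S=S_{P'}$ and $\Omega=\Omega_{P'}$. Let $\tau$ be a Laurent monomial with $v(\tau)=1$, taking $\tau=t$ if $q=1$. It is a boundary equation at $P'$.

Let $\ell\neq v$ be another valuation of the form (4.2). We call $\ell(\gamma)$ the *level* of $\gamma$, and $v(\gamma)$ its *value*. Let $w$ be the primitive lattice vector with $\ell(w)=0$ and $v(w)>0$, and put $W=\chi^w$.

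We say that $\ell$ is *left* if its slope is smaller than that of $v$, so that $j(w)>0$. Otherwise it is *right*, and $j(w)<0$. For an integer $c\ge0$, put
$$\Pi=\begin{cases}\{\gamma:\ell(\gamma)\ge c,\ 0\le j(\gamma)<j(w)\}&\text{(left)},\\ \{\gamma:\ell(\gamma)\ge c,\ j(w)\le j(\gamma)<0\}&\text{(right)},\end{cases}\qquad \Sigma=\Pi+\mathbb Z_{\ge0}w .$$
Thus $\Sigma$ is $\{\ell\ge c,\ j\ge0\}$ or $\{\ell\ge c,\ j<0\}$, respectively. The set $\Pi$ consists of the lattice points of a convex region, and has exactly one point at each level $\ge c$.

We have
$$v=\alpha\ell+\beta j,\qquad\alpha>0,\quad\beta\, j(w)>0.\tag{5.1}$$
So every series supported on $\Sigma$ defines an element of $S$.

A *family* is a vector space $U$ of series supported on $\Sigma$ with the following two properties.

* **(F1)** There is $\lambda\in k$, nonzero unless $j(w)=-1$, such that for each $\gamma\in\Pi$ some $g_\gamma\in U$ has lowest-level part $\chi^\gamma/(1-\lambda W)$ and no term in $\Pi$ other than $\chi^\gamma$.
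* **(F2)** Either the level $c$ parts of the elements of $U$ are all proportional, or some $h\in U$ has no term in $\Pi$ and has level $c$ part $\chi^{\gamma+w}(1+O(W))$. Here $\gamma$ is the level $c$ point of $\Pi$.

By (5.1), $\chi^\gamma$ is the unique term of least value in $g_\gamma$. Put $M(U)=S\,dU\subset\Omega$.

**Lemma 5.1.** *If $q=1$, then $M(U)$ is generated by forms $d(t^n)$ and $d(t^nz)$.*

*Proof.* The family is left, and $j(w)\ge2$. Let $n$ be the least value on $\Sigma$. Adding $(1,-1)$ preserves value and increases level. So $t^n$, $t^{n+1}$ and $t^{n+1}z$ have exponents in $\Pi$.

The forms $t\,d(t^n)$, $d(t^{n+1})$ and $d(t^{n+1}z)$ generate $t^{n+1}\Omega$. By Nakayama's lemma, $t^{n+1}\Omega\subset M(U)$.

If $\Sigma$ has a second point of value $n$, then the exponent of $t^nz$ lies in $\Pi$. Modulo $t^{n+1}\Omega$, the module $M(U)$ is generated by $d(t^n)$ and, in that case, $d(t^nz)$. ∎

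For the rest of this section, assume $q>1$. Each $\chi^\gamma$ is then a unit times $\tau^{v(\gamma)}$, and $dt/t,\ ds/s$ is a basis of $\Omega$. Write
$$[\gamma]=d\chi^\gamma/\chi^\gamma,\qquad\gamma\wedge\delta=\det(\gamma,\delta)\bmod p .$$
Since $dg_\gamma\in\chi^\gamma([\gamma]+\tau\Omega)$, we have
$$\gamma,\delta\in\Pi,\quad\gamma\wedge\delta\ne0\quad\Longrightarrow\quad\tau^{\max(v(\gamma),v(\delta))}\Omega\subset M(U).\tag{5.2}$$

Call a module *monomial* if it equals $S\,d\chi^\delta+\tau^b\Omega$, with $\delta\notin p\mathbb Z^2$ and $b\ge v(\delta)$.

Call $M(U)$ *special* if $\Pi$ has a unique point $\gamma$ of least value, $\gamma\wedge w\neq0$, and $M(U)=S\eta+\tau^b\Omega$. Here we require that $b\geq v(\gamma)$, that $\eta$ be exact with the same initial form as $d\chi^\gamma$, and that
$$\eta=(\text{unit})\cdot\chi^\gamma\big([\gamma]+\theta[w]\big),\qquad\theta=(\text{unit})\cdot W.\tag{5.3}$$

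**Lemma 5.2.** *The module $M=M(U)$ is monomial or special. It contains $d\chi^\delta$ for every $\delta\in\Pi$ that is not of least value.*

*Proof.* Choose $\gamma$ of least value in $\Pi$, and $\gamma+e$ of least value in $\Pi\setminus\{\gamma\}$. By convexity we may take $e$ primitive. Let $L=\gamma+\mathbb Re$, and let $B$ be the least value on $\Pi\setminus L$.

If $j(w)=-1$, then $j(\gamma)=-1$, $e=(1,0)$ and $B=\infty$, and we read $\tau^B$ as $0$.

Otherwise, the convex hull of $\gamma$, $\gamma+e$ and a point attaining $B$ contains a unimodular lattice triangle. Two vertices of such a triangle are linearly independent modulo $p$. So (5.2) gives $\tau^B\Omega\subset M$.

**Case 1: $B\le v(\gamma+w)$.** Every point of $\Sigma\setminus\Pi$ has value at least $B$. So $M$ is generated by $\tau^B\Omega$ and the forms $d\chi^\delta$ with $\delta\in\Pi$. Taking $\delta$ of least value in $\Pi\setminus p\mathbb Z^2$ shows that $M$ is monomial. Both assertions follow.

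**Case 2: $B>v(\gamma+w)$.** We first show that
$$v(e)>0,\qquad\ell(\gamma)=c,\qquad\ell(e)=1.\tag{5.4}$$
If two pairs of points of $\Pi$ have the same total level, then their sums differ by $0$ or $\pm w$. We use this in the second and third steps.

* Suppose $v(e)=0$. Then $|j(e)|=q$, so some lattice point of value $v(\gamma)+1$ has $j$-coordinate between those of $\gamma$ and $\gamma+e$. It is a point of the segment joining them, plus $(1/q,0)$. Hence it lies in $\Pi\setminus L$, contradicting $B>v(\gamma+w)$.
* Suppose $\ell(\gamma)>c$. The points of $\Pi$ at levels $\ell(\gamma)\pm1$ have total value at most $2v(\gamma)+v(w)$. Each therefore has value below $B$. So they lie on $L$, on opposite sides of $\gamma$. Since $v(e)>0$, this contradicts the choice of $\gamma$.
* Suppose $\ell(e)\ge2$. The points of $\Pi$ at levels $c+1$ and $c+\ell(e)-1$ lie off $L$, since $e$ is primitive. Their total value is at most $v(\gamma+e)+v(\gamma+w)<2B$, a contradiction.

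This proves (5.4). In particular $(e,w)$ is a basis of $\mathbb Z^2$. Put $T=\chi^e$.

Delete from all series the terms with exponent in $(\Pi\setminus L)+\mathbb Z_{\ge0}w$. This changes their differentials only by elements of $\tau^B\Omega$. The remaining series lie in $\chi^\gamma k[[T,W]]$, and $g_\gamma,\ g_{\gamma+e}$ become
$$g=\chi^\gamma\Big(\frac1{1-\lambda W}+O(TW)\Big),\qquad g'=\chi^\gamma T\Big(\frac1{1-\lambda W}+O(TW)\Big).$$

*Case 2a: the element $h$ of (F2) exists, or $\gamma\in p\mathbb Z^2$.* Then $M$ contains a form in $\chi^\delta([\delta]+\tau\Omega)$ for each of $\delta=\gamma,\ \gamma+e,\ \gamma+w$. For the last, use $dh$, or use $\lambda^{-1}dg$ when $\gamma\in p\mathbb Z^2$. Two of these three exponents are independent modulo $p$. Hence
$$\tau^{B'}\Omega\subset M,\qquad B'=v(\gamma)+\max(v(e),v(w))\le B .$$
Let $e'\in\{e,w\}$ have the smaller value. All remaining terms of value below $B'$ have exponents in $\gamma+\mathbb Z_{\ge0}e'$.

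If $\gamma\wedge e'\ne0$, then $M=S\,d\chi^\gamma+\tau^{v(\gamma+e')}\Omega$. Otherwise the differentials of these terms are all multiples of $[e']$. Then $M=S\,d\chi^\delta+\tau^{B'}\Omega$, with $\delta=\gamma+e'$ if $\gamma\in p\mathbb Z^2$, and $\delta=\gamma$ if not. So $M$ is monomial.

*Case 2b: we are not in Case 2a, and $\gamma\wedge e\ne0$.* By (F2), every series is a scalar multiple of $g$ plus a series divisible by $\chi^\gamma T$. By (5.2),
$$M=S\,dg+\tau^{v(\gamma+e)}\Omega .$$
This is monomial if $\lambda=0$ or $\gamma\wedge w=0$. Otherwise $dg$ has the form (5.3), and $M$ is special.

*Case 2c: we are not in Case 2a, and $\gamma\wedge e=0$.* Now $[\gamma]=n[e]$ for some $n\in\mathbb F_p^*$. Also $\gamma\wedge w\ne0$, and $\lambda\ne0$ because $j(w)\neq-1$. Writing dots for elements of $(T,W)$, we have
$$dg=\chi^\gamma\big((n+\cdots)[e]+\lambda W(1+\cdots)[w]\big),$$
$$dg'=\chi^\gamma T\big((n+1+\cdots)[e]+\lambda W(1+\cdots)[w]\big).$$
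Therefore
$$dg\wedge dg'=-\lambda\,\chi^{2\gamma}TW(1+\cdots)\,[e]\wedge[w].$$
For every $f\in\chi^\gamma T\,k[[T,W]]$, the form $dg\wedge df$ is divisible by $\chi^{2\gamma}TW$. So $M=S\,dg+\tau^b\Omega$ with $b=\min(B,v(\gamma+e+w))$, and $M$ is special.

Finally, in all three subcases $M$ contains every form of order at least $\min(B,v(\gamma+e+w))$. For $\delta\in\Pi\setminus\{\gamma\}$, all terms of $g_\delta-\chi^\delta$ have at least this value. Hence $d\chi^\delta\in M$. ∎

The next lemma shows that cancellation between different families does not create base points.

**Lemma 5.3.** *Let $M$ be the sum of a monomial module and finitely many modules $M(U)$, for families with pairwise distinct valuations $\ell$. Then $N(M)$ is pure.*

*Proof.* Write the summands as $S\eta_i+\tau^{b_i}\Omega$, with $\eta_i$ as in (5.3) and $\theta_i=0$ in the monomial case. Put $a_i=v(\gamma_i)$, and let $a_1$ be the least of these. By (4.1), $N(M)$ is generated by powers of $\tau$ and the elements $\eta_1\wedge\eta_i$.

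By (5.3), $\eta_1\wedge\eta_i$ is zero or a unit times a power of $\tau$, except possibly when both summands are special and
$$\gamma_1\wedge\gamma_i=0,\qquad v(w_1)=v(w_i)=:\nu .$$
In that case it has order at least $a_1+a_i+\nu$. It suffices to find $\delta\in\Pi_1\cup\Pi_i$ with
$$\delta\wedge\gamma_1\neq0,\qquad v(\delta)\le a_i+\nu.\tag{5.5}$$
Indeed, $\gamma_1$ and $\gamma_i$ are nonzero and parallel modulo $p$. So (5.2) then gives $\tau^{a_i+\nu}\Omega\subset M$, and hence $\tau^{a_1+a_i+\nu}\in N(M)$.

*Suppose the families are on opposite sides.* Put $\delta=\gamma_i+w_1$, which satisfies (5.5). Its $j$-coordinate lies in the range defining $\Pi_i$ or in the range defining $\Pi_1$.

In the first case $\delta\in\Pi_i$, because $\ell_i(w_1)>0$. In the second case, apply (5.1) to $\ell_1$. We have $v(\gamma_i)\ge v(\gamma_1)$ and $\beta j(\gamma_i)\le\beta j(\gamma_1)$. Hence $\ell_1(\delta)=\ell_1(\gamma_i)\ge\ell_1(\gamma_1)$, and $\delta\in\Pi_1$.

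*Suppose the families are on the same side.* Let $\gamma,w,\ell,\Pi,\Sigma$ belong to the family whose slope is nearer to that of $v$, and let $w'$ belong to the other. Put $\delta=\gamma+w'$, which satisfies (5.5).

Since $\ell(w')>0$, we have $\delta\in\Sigma$. It has the same value as $\gamma+w$, which is the unique point of least value in $\Sigma\setminus\Pi$. As $w'\ne w$, it follows that $\delta\in\Pi$. ∎

## 6. Proof of Theorem C

We use induction along the free points of the path. Put $a=\operatorname{ord}M_P$. Call $M_P$ *good* if $N(M_P)$ is tame and one of the following holds in suitable coordinates at $P$.

* **(I)** $p\nmid a$, and $d(t^a)\in M_P$.
* **(II)** $p\mid a$, and $t^a\,ds\in M_P$.
* **(III)** $d(t^as)\in M_P$, the immediate predecessor of $P$ is free with coordinates $(s^-,t)$, and $s=s^-/t$.
* **(IV)** $p\mid a$, $p\ne2$, the forms $t^as\,ds$ and $t^a\,dt$ lie in $M_P$, and $M_P\subset t^a(\mathfrak m_P\,ds+S_P\,dt)$.

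We record how exact forms give these types. Suppose $dx\in M_P$ has order $a$. After removing from $x$ the monomials that are $p$-th powers, we have $x=t^ah$.

**(6.1)** *If $p\nmid a$ and $h$ is a unit, then (I) holds. If $p\mid a$ and $dx$ is primitive, then (II) holds.*

For the first statement, absorb an $a$-th root of $h$ into $t$. For the second, take $s=h-h(P)$.

Since $M_P$ is generated by exact forms, it follows that
$$M_P\subset t^a\big(S_P\,ds+\mathfrak m_P\,dt/t\big)\quad\text{unless (I) holds in some coordinates}.\tag{6.2}$$

**Proposition 6.1.** *The module $M_P$ is good at every free point $P$ of the path.*

*Proof.* At $O$, take $(s,t)=(y,u)$. Then (II) holds with $a=0$, and $N(M_O)=(t)$.

Suppose $M_P$ is good. Let $P'$ be the next free point on the path, and use the notation of §5.

The new generators of $M_{P'}$ come from the curves $C$ having $P$, but not $P'$, as a point. Each such curve has a next free point $Q\ne P'$, lying on a divisor with a valuation $\ell$ of the form (4.2). Call $C$ *central* if $\ell=v$. Otherwise call it left or right according to $\ell$.

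**Step 1: choice of coordinates.** Use coordinates of type (I) if possible, and otherwise coordinates of whichever type holds. At $O$ use $(y,u)$.

If there are right curves, let $n_0$ be the least $t$-order of a nonzero element of their spaces $V_C$. By Lemma 4.1(b), some such element has order $n_0$ and a simple pole at $P$. By Lemma 4.1(c), all such elements have proportional initial forms
$$t^{n_0}f(s)/s,\qquad f(0)\neq0 .$$
In type (III), the same lemma shows that $f$ is constant. At $O$, the initial forms are multiples of $t^{n_0}/s$ directly from the definition of $V_C$. In all other cases, replace $s$ by $s/f(s)$. This preserves (I), (II) and (IV). We may therefore assume that $f$ is constant.

**Step 2: the old generators.** Let $M^{\rm old}=S\cdot M_P\subset\Omega$. Since $v(s)\le v(t)$, the definition of the types and (6.2) show that its least order is attained by a form $d\chi^\delta\in M^{\rm old}$, where

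* $\delta=(a,0)$ in type (I);
* $\delta=(a,1)$ in types (II) and (III);
* $\delta=(a,2)$ or $(a+1,0)$ in type (IV).

This form is primitive at $P'$. If $q=1$, it is of the form $d(t^n)$ or $d(t^nz)$.

Up to a power of $t$, a tame ideal at $P$ is $(t,s^n)$, $(\sigma,t^n)$ or $(\sigma)$, where $n\geq 0$ and $(\sigma,t)$ are coordinates. Its extension to $S$ is pure if $q>1$, and tame if $q=1$. A generator of $\bigwedge^2\Omega_P$ is a power of $\tau$ times a generator of $\bigwedge^2\Omega$.

Hence $N(M^{\rm old})$ is tame. If $q>1$ it is pure, and then $M^{\rm old}$ is monomial by (4.1).

**Step 3: the left and right curves.** Fix $\ell\ne v$, and let $g$ lie in a space $V_C$ belonging to $\ell$. The $\ell$-initial form of $\psi_P$ was described in the proof of Lemma 4.1(c). It shows that the unique term of least value in $\psi_P$ is a power of $t$ for a left curve, and a power of $s$ for a right curve.

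Expanding $1/\psi_P$ as a geometric series gives a Laurent expansion of $g$ with the following properties.

* Its lowest-level part is the expansion, in powers of $W$, of the $\ell$-initial form of $g$.
* For a left curve, all terms have $j\ge0$.
* For a right curve, the part of lowest degree in $t$ is the initial form of $g$ along $t=0$.

For right curves, discard for the moment all terms with $j\ge0$. By Lemma 4.1(c), this leaves the lowest-level part unchanged.

Let $U_\ell$ be the span of the resulting series, closed under sums whose levels tend to infinity. Taking this closure does not change the module generated by the differentials, because submodules of $\Omega$ are closed. Let $c$ be the least level that occurs.

Then $U_\ell$ is a family. Indeed, take a curve attaining $c$. Lemma 4.1(b,c) gives series with lowest-level parts $\chi^\gamma/(1-\lambda W)$ for all $\gamma\in\Pi$. Here $\lambda=\zeta^{-1}$ on the left and $\lambda=\zeta$ on the right. We can have $\zeta=0$ only for slope one, where $j(w)=-1$. Successive subtraction removes the other terms in $\Pi$, which gives (F1). Property (F2) follows in the same way from (4.3).

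We now check that discarding terms did not change the total module. Let $M^-$ be the sum of the modules $M(U_\ell)$ over the right families. By Nakayama's lemma, it suffices to show that each discarded term $t^ns^j$ has differential in $\mathfrak m_{P'}M^-$. Such terms have $n\ge n_0$ and $j\ge0$.

For some right family, $\Pi$ contains $(n_0,-1)$, and hence $(n_0+1,-1)$. Their determinant is $1$. So (5.2) handles all discarded terms with $n>n_0$.

By Step 1, a discarded term with $n=n_0$ can come only from an element of order $n_0$ with a multiple pole at $P$. In its family, $(n_0,-2)\in\Sigma$. We cannot have $j(w)=-1$, since then $(n_0-1,-1)\in\Pi$, contradicting the choice of $n_0$. So $(n_0,-2)$ and $(n_0,-1)$ both lie in $\Pi$.

If $p\nmid n_0$, then (5.2) again applies. If $p\mid n_0$, then $d(t^{n_0}/s)\in M^-$ by Lemma 5.2, and
$$d(t^{n_0}s^j)=-j\,s^{j+1}\,d(t^{n_0}/s)\in\mathfrak m_{P'}M^- .$$
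This completes the check.

Put $M'=M^{\rm old}+\sum_{\ell\neq v}M(U_\ell)$ and $a'=\operatorname{ord}M'$. We claim:

**(6.3)** *The ideal $N(M')$ is tame, and it is pure if $q>1$. The module $M'$ contains a primitive exact form $\eta$ of order $a'$ with the same initial form as some $d\chi^\delta$. If $q=1$, we may take $\eta=d(t^{a'})$ or $d(t^{a'}z)$.*

For $q>1$ this follows from Lemmas 5.2 and 5.3. For $q=1$, use Lemma 5.1, Step 2 and (4.1). They show that $N(M')$ is generated by $N(M^{\rm old})$ times an integer power of $t$, together with wedges of forms $d(t^n)$ and $d(t^nz)$. Each such wedge is a constant times $t^N$ or $t^Nz$. So $N(M')$ is tame.

Suppose $M_{P'}$ has order $a'$. Then $\eta$ gives type (I) or (II) by (6.1), except when $q=1$, $z(P')=0$ and $\eta=d(t^{a'}z)$. In that case it gives type (III). In particular, the induction step is complete if there are no central curves.

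**Step 4: the central curves.** Let $M''$ be generated by $dV_C$ for the central curves, so that $M_{P'}=M'+M''$. Let $c$ be the least order along $E$ of an element of these spaces. By Lemma 4.1, one of them contains elements $g_n$, for $n\ge c$, with initial forms
$$\tau^nz^{\kappa_n}/(z-\zeta),\qquad\zeta\ne z(P').$$
Here $\kappa_n=0$ if $q=1$, and $\zeta\ne0$ if $q>1$. Each $g_n$ is a unit times $\tau^n$. The initial form of $dg_n/g_n$ is
$$\omega_n=n\,\frac{d\tau}\tau+\Big(\frac{\kappa_n}z-\frac1{z-\zeta}\Big)dz .$$
We compute
$$\omega_c\wedge\omega_{c+1}=\Big(\frac{c\kappa_{c+1}-(c+1)\kappa_c}{z}+\frac1{z-\zeta}\Big)\frac{d\tau}\tau\wedge dz.\tag{6.4}$$
This is nonzero and has at most a simple zero at $P'$.

Let $\bar\eta$ be the initial form of $\tau^{-a'}\eta$. By (6.3), the coefficient of $\bar\eta\wedge\omega_n$ is a unit at $P'$ times a polynomial of degree at most one in $z$. Thus:

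**(6.5)** *Each $\bar\eta\wedge\omega_n$ vanishes identically or has at most a simple zero at $P'$. By (6.4), it does not vanish identically for both $n=c$ and $n=c+1$.*

*Case A: the initial forms of order $c$ are not all proportional.* By (4.3), there are functions $g,g'$ in the span of the central spaces with initial forms $\tau^c\phi$ and $\tau^c\phi z$, where $\phi$ is a unit at $P'$. Then $dg'-z\,dg$ has initial form $\tau^c\phi\,dz$. Since one of $c$ and $c+1$ is prime to $p$, we obtain
$$\tau^{c+1}\Omega\subset M''\subset\tau^c\Omega .$$

If $a'\le c$, then $N(M_{P'})=N(M')+\eta\wedge M''$. The last ideal lies between $(\tau^{a'+c+1})$ and $(\tau^{a'+c})$, so it is tame. The type is given by $\eta$.

If $a'>c$, then $M_{P'}=M''$, and one of $dg,\ dg'$ is primitive of order $c$. So $N(M_{P'})$ lies between $(\tau^{2c+1})$ and $(\tau^{2c})$, and is tame. By (6.1), we have type (I) from $g_c$ if $p\nmid c$, and type (II) if $p\mid c$.

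*Case B: the initial forms of order $c$ are all proportional.* Then $M''\subset S\,dg_c+\tau^{c+1}\Omega$.

Suppose $a'\le c$. If $\bar\eta\wedge\omega_c\not\equiv0$, the least order in $\eta\wedge M''$ is attained by $\eta\wedge dg_c$. Otherwise it is attained by $\eta\wedge dg_{c+1}$. In both cases (6.5) shows that $\eta\wedge M''$ is tame. Hence $N(M_{P'})$ is tame, and the type is given by $\eta$.

Suppose $a'>c$. Then $N(M_{P'})$ has order at least $2c+1$ and contains $dg_c\wedge dg_{c+1}$. It is tame by (6.4). By (6.1), $dg_c$ gives type (I) or (II), unless $p\mid c$ and $\omega_c$ vanishes at $P'$.

In this remaining case the zero of $\omega_c$ is simple. Rescale $\tau$ by a unit so that $g_{c+1}=\tau^{c+1}$. Then $\tau^c\,d\tau\in M_{P'}$. Write $g_c=\tau^ch$ and put $\sigma=\partial h/\partial z$.

The restriction of $\sigma$ to $E$ has a simple zero at $P'$, so $(\sigma,\tau)$ are coordinates there. Also $p\ne2$, since a derivative cannot have a simple zero in characteristic two. Modulo $\tau^c\,d\tau$, the form $dg_c$ is a unit times $\tau^c\sigma\,d\sigma$. Since $M_{P'}\subset S\,dg_c+\tau^{c+1}\Omega$, type (IV) holds. ∎

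*Proof of Theorem C.* The case $P^*=O$ is trivial. Otherwise, let $E$ be the boundary at $P^*$, and consider the last step $P\to P'=P^*$ of the induction.

First suppose that $E$ is a divisor on $Z$. Its curve $C$ is central, and $V_C$ contains an element of order zero, because $I/\psi$ contains a function that is nonconstant on $E$. Lemma 4.1 gives $g_0,g_1\in V_C$, where $g_0$ has initial form $1/(z-\zeta)$ and $g_1$ is a unit times $\tau$. Their differentials generate all regular $1$-forms at $P^*$. So $N_{P^*}(Z)$ is principal. From now on, assume that $E$ is not a divisor on $Z$.

(1) A central curve would give a free point of $E$ in $\mathcal K(Z)$. So there are no central curves, and $M_{P^*}=M'$. Since $q>1$, the ideal $N(M_{P^*})$ is pure by (6.3).

(2) Here $u$ is a boundary equation at every point of the path. Since $E$ is contracted on $Z$, the module $M_{P^*}$ has order at least one. The form $du$ is primitive of order one, so
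$$N(M_{P^*})=du\wedge M_{P^*}.$$
The ideal generated by $du\wedge dy$ is pure.

Consider a curve $C$ at the step where it leaves the path, and take $t=u$ there. At this step $q=1$, so $C$ is left or central. For a left family, Lemma 5.1 shows that $du\wedge M(U_\ell)$ is pure. For the central curves, $du\wedge M''$ is contained in $(t^{c+1})$ and contains $du\wedge dg_c$, which is a unit times $t^{c+1}$. So this ideal is pure too.

These ideals remain pure at all later points of the path. Their sum $N(M_{P^*})$ is therefore pure. ∎

This completes the proof of Theorem A.

## References

[Ab] S. Abhyankar, *Local uniformization on algebraic surfaces over ground fields of characteristic $p\ne0$*, Ann. of Math. 63 (1956), 491–526.

[Br] A. Bridy, *Automatic sequences and curves over finite fields*, Algebra Number Theory 11 (2017).

[CDLL] F. Castillo, D. Duarte, M. Leyton-Álvarez, A. Liendo, *Nash blowup fails to resolve singularities in dimensions four and higher*, Ann. of Math. 203 (2026), 677–694.

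[DJN] D. Duarte, J. Jeffries, L. Núñez-Betancourt, *Nash blowups of toric varieties in prime characteristic*, Collect. Math. 75 (2024), 629–637.

[DN1] D. Duarte, L. Núñez-Betancourt, *Nash blowups in prime characteristic*, Rev. Mat. Iberoam. 38 (2022), 257–267.

[DN2] D. Duarte, L. Núñez-Betancourt, *Higher Nash blowups of normal toric varieties in prime characteristic*, arXiv:2002.07081.

[GS] G. González-Sprinberg, *Éventails en dimension 2 et transformé de Nash*, Publ. Centre Math. E.N.S. (1977), 1–68.

[Hi] H. Hironaka, *On Nash blowing-up*, in Arithmetic and Geometry II, Progr. Math. 36, Birkhäuser, 1983, 103–111.

[Li] J. Lipman, *Rational singularities, with applications to algebraic surfaces and unique factorization*, Publ. Math. IHÉS 36 (1969), 195–279.

[No] A. Nobile, *Some properties of the Nash blowing-up*, Pacific J. Math. 60 (1975), 297–305.

[Se] J. G. Semple, *Some investigations in the geometry of curve and surface elements*, Proc. London Math. Soc. (3) 4 (1954), 24–49.

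[Sp] M. Spivakovsky, *Sandwiched singularities and desingularization of surfaces by normalized Nash transformations*, Ann. of Math. 131 (1990), 411–491.

[To] R. Toh-Yama, *Higher Nash blowups of the $A_3$-singularity*, Comm. Algebra 47 (2019).

[Ya] T. Yasuda, *Higher Nash blowups*, Compos. Math. 143 (2007); arXiv:math/0512184.

[ZS] O. Zariski, P. Samuel, *Commutative Algebra*, Vol. II, Van Nostrand, 1960.
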